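\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ev}{ev}
\title[Liouville cobordisms between lens spaces]{Liouville cobordisms between lens spaces:\\ rigidity in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Liouville cobordisms between quotients of the standard contact sphere $S^{2n-1}$ by finite subgroups of $U(n)$. We prove that the two groups are conjugate, and that the cobordism is an h-cobordism, in three situations: when the universal covering of the positive end extends over the cobordism; when the ends are 3-dimensional lens spaces of the same order; and, with no assumption on the cobordism, when the ends are lens spaces and the positive one is the link of a terminal singularity. The first case classifies all these quotients up to positive contactomorphism. The last one shows that the link of an isolated terminal cyclic quotient singularity has no exact filling, which is Zhou's conjecture for cyclic groups. We construct the covering from a family of holomorphic spheres of degree one, and we control the degenerations of this family with equivariant Floer theory.
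\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $n\geq2$ and let $G\subset U(n)$ be a finite group acting freely on the unit sphere. The standard contact structure descends to
$$Y(G)=S^{2n-1}/G,$$
the link of the isolated singularity $\C^n/G$. When $G$ is cyclic, $Y(G)$ is a \emph{lens space}. For instance, $L(p,q)$ corresponds to the group generated by ${\rm diag}(e^{2\pi i/p},e^{2\pi iq/p})$. We write the eigenvalues of $g\in G$ as $e^{2\pi i\theta_j(g)}$ with $\theta_j(g)\in(0,1]$ and put
$$\age(g)=\theta_1(g)+\dots+\theta_n(g).$$
With this convention $\age(1)=n$, and
\begin{equation}\label{agesum}
\age(g)+\age(g^{-1})=n\quad\text{for }g\neq1.
\end{equation}
We call $G$ \emph{terminal} if $\age(g)>1$ for all $g\in G$. This is the Reid--Tai condition for $\C^n/G$ to be a terminal singularity. Since $\age(g)\geq n/|G|$, it holds whenever $n>|G|$.

A \emph{Liouville cobordism} from $Y_-$ to $Y_+$ is a compact connected exact symplectic manifold $(W,d\lambda)$ with concave boundary $Y_-$ and convex boundary $Y_+$, such that $\lambda$ induces the given cooriented contact structures. A contactomorphism is \emph{positive} if it preserves the coorientation. It then gives rise to such a cobordism, diffeomorphic to a product.

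Sa\u glam \cite{Sag} showed with holomorphic curves that a positive contactomorphism between $L(p,q)$ and $L(p,q')$ forces $q'\equiv q^{\pm1}\bmod p$, provided that $p$ is prime and $1<q,q'<p-1$. His conclusion says that the two groups are conjugate in $U(2)$. We prove that this rigidity holds in every dimension, for every group, and for much more general cobordisms.

\begin{thm}\label{main}
Let $G_\pm\subset U(n)$, $n\geq2$, be finite groups acting freely on $S^{2n-1}$, and let $W$ be a Liouville cobordism from $Y_-=Y(G_-)$ to $Y_+=Y(G_+)$. Assume one of the following.
\begin{enumerate}[label=\textrm{(\roman*)}]
\item\label{i} The universal covering of $Y_+$ extends to a $G_+$-covering of $W$, that is, $\pi_1(Y_+)\to\pi_1(W)$ has a left inverse.
\item\label{ii} $n=2$, $G_+$ is cyclic and $|G_-|\geq|G_+|$.
\item\label{iii} $n\geq3$, $G_\pm$ are cyclic and $G_+$ is terminal.
\end{enumerate}
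Then $G_-$ and $G_+$ are conjugate in $U(n)$, and $W$ is an h-cobordism.
\end{thm}

In \ref{ii} and \ref{iii} nothing is assumed about $W$.

\begin{cor}\label{cor}
\begin{enumerate}[label=\textrm{(\arabic*)}]
\item $Y(G_-)$ and $Y(G_+)$ are positively contactomorphic if and only if $G_-$ and $G_+$ are conjugate in $U(n)$.
\item If two lens spaces of dimension $2n-1\geq3$ are joined by a strong symplectic cobordism which is an integral homology cobordism, then their groups are conjugate in $U(n)$.
\item A Liouville cobordism from $L(p',q')$ to $L(p,q)$ can exist only if $p'\leq p$. For $p'=p$ it exists if and only if $q'\equiv q^{\pm1}\bmod p$.
\item If $G\neq1$ is cyclic and terminal, then $Y(G)$ has no exact filling. In particular, no lens space of order $p\geq2$ and dimension at least $2p+1$ is exactly fillable.
\end{enumerate}
\end{cor}
\begin{proof}
A product satisfies \ref{i}, and a conjugating unitary map induces a positive contactomorphism. This gives (1). In (2) we have $H^2(W,\partial W;\R)=0$, so the local primitives of the symplectic form at the boundary extend to a global one. The map $\pi_1(W)\to H_1(W)\cong G_+$ then verifies \ref{i}. Statement (3) follows from \ref{ii}. For (4), remove a Darboux ball from a filling and apply \ref{iii} with $G_-=1$.
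\end{proof}

The smooth classification of the manifolds $Y(G)$ is due to Reidemeister, Franz and de Rham, and Atiyah and Bott \cite{AB} extended it to h-cobordisms. It sees only the real representation underlying $\C^n$. Abreu, Macarini and Moreira \cite{AMM} exhibited diffeomorphic lens spaces that are not contactomorphic. They also showed that for prime order the standard contact structure is determined by the diffeomorphism type and the total Chern class. In dimension three, Chen \cite{Chen} proved that symplectic homology cobordisms between standard lens spaces are smoothly trivial, so (2) is a version of his theorem in all dimensions. Stein cobordisms between 3-dimensional lens spaces are studied in \cite{ER}.

Zhou \cite{ZRP,ZQ} conjectured that $Y(G)$ has no exact filling for any terminal $G\neq1$. He proved this for $\R P^{2n-1}$, $n\geq3$, which had been conjectured by Eliashberg (see also \cite{GN}). He also proved it for $n=3$, for odd $n$ when $G$ has an even number of conjugacy classes, and for several further families. Statement (4) settles the conjecture for all cyclic groups. The closest precursors of \ref{iii} are the restrictions on exact orbifold fillings in \cite{GZ,ZQ}, which determine the singularity for $Y_+=\R P^{2n-1}$ when $n$ is not a power of two.

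The proof reduces \ref{ii} and \ref{iii} to \ref{i}. In Section \ref{scheme} we set up an orbifold version of the family of spheres used by Eliashberg, Floer and McDuff \cite{McD}. This family extends the covering of $Y_+$ over the complement of the degenerate curves. In Section \ref{comp} we show that the degenerate curves do not obstruct a further extension. In case \ref{iii} this requires $c_1(W)$ to be torsion, which we prove in Section \ref{app}. There we combine Zhou's filtration by boundary Conley--Zehnder indices \cite{ZQ} with an equivariant cap product, which is a form of Seidel's connection \cite{SeiC}. The passage to a group action on a ball follows \cite{ZQ}, and the relation between ages and Reeb orbits comes from \cite{MR,GZ}.

\begin{rmk}
(1) Some hypothesis is needed for $n=2$, since $D^*S^2$ minus a ball is a Liouville cobordism from $S^3$ to $\R P^3$. Exactness is needed in \ref{iii}, since a resolution of $\C^n/G_+$ gives a strong filling.

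(2) We do not know whether \ref{iii} holds without the assumptions that $G_+$ is terminal and that the groups are cyclic. In particular, we do not prove Zhou's conjecture for non-cyclic groups.

(3) We use the standard analytic results on orbifold curves \cite{CR,Chen,MS}, on Floer theory for exact orbifolds \cite{GZ}, and on neck-stretching \cite{BEHWZ}. All moduli spaces that we count are regular for generic data, and no virtual technique is involved.
\end{rmk}

\section{Holomorphic curves in the completed cobordism: the general scheme}\label{scheme}
Let $\widehat W$ be the completion of $W$. Its negative end is a punctured neighbourhood of the origin in $\C^n/G_-$. Adding the origin, which we call $o$, gives an exact symplectic orbifold $X=\widehat W\cup\{o\}$. After rescaling $\lambda$, there is a compact $X_0\subset X$ with
$$X\setminus X_0=(\C^n\setminus B)/G_+,$$
where $B$ is the closed unit ball. A map from a surface to $X$ always means an orbifold map, so it lifts locally to the chart at $o$. A point of the domain is \emph{twisted} if the lift has non-trivial monodromy around it.

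In Sections \ref{scheme} and \ref{comp}, $G_+$ is cyclic of order $p\geq2$. We choose coordinates $z=(z_1,z')$ in which it is generated by a diagonal matrix $g$ with first entry $e^{2\pi i/p}$.

\subsection{A partial compactification}
We enlarge the $z_1$-plane to $\C P^1$ and obtain
$$\overline X=X\cup D,\qquad D=(\{\infty\}\times\C^{n-1})/G_+.$$
The only orbifold point on $D$ is $q_\infty=(\infty,0)$. Fix a rotation invariant area form on $\C P^1$ which is standard for $|z_1|\leq2$. Its product with the standard form on $\C^{n-1}$ extends $d\lambda|_{X_0}$ to a symplectic form $\omega$ on $\overline X$, and $\omega$ is exact on $X$. Let $J$ be a compatible almost complex structure which is standard outside $X_0$ and near $o$, and generic elsewhere.

The function $F=z_1^{-p}$ is holomorphic near $D$ and vanishes exactly on $D$. No non-constant closed curve lies in $D$. For a non-constant closed $J$-curve $u$, the number $D\cdot u$ is $1/p$ times the number of zeros of $F\circ u$, counted with multiplicity. An intersection away from $q_\infty$ contributes at least $1$. By Stokes' theorem the area of $u$ is a fixed positive multiple of $D\cdot u$, so $u$ meets $D$.

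The spheres $\C P^1\times\{z'\}$ with $|z'|\geq1$ will be called \emph{standard lines}. They are regular, and their class $\ell\in H_2(\overline X;\Q)$ satisfies $D\cdot\ell=1$ and $c_1(\ell)=2$. Put
$$O=\{|z'|>1\}\subset X.$$
By the maximum principle for $|z'|^2$, a non-constant closed curve which meets $O$, or which misses the interior of $X_0$, covers a standard line. Hence all simple closed curves are regular for generic $J$, also when they are constrained to pass through $q_\infty$.

Let $\M$ be the space of unparametrized $J$-spheres of class $\ell$ which have no twisted points and avoid $q_\infty$. Such a sphere meets $D$ once and transversely, so it is simple. Thus $\M$ is an oriented manifold of dimension $2n-2$. We denote the intersection point with $D$ by
$$\kappa:\M\to D\setminus\{q_\infty\},$$
the universal curve by $\U\to\M$, and its evaluation map by $\ev:\U\to\overline X$. The map $\ev$ is a diffeomorphism over $O$.

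\subsection{The degenerate curves}
\begin{lem}\label{limit}
The map $\kappa$ is proper. If $\kappa(u_i)\to q_\infty$, then a subsequence converges to a stable orbifold curve all of whose nodes lie over $q_\infty$. Each non-constant component of this curve meets $D$ at exactly one point of its domain, and this point is mapped to $q_\infty$.
\end{lem}
\begin{proof}
Suppose that $\kappa(u_i)$ converges in $D$. The curves stay in a compact set, so a subsequence converges to a stable orbifold curve of genus zero \cite{CR}. Its domain $\Sigma$ can have twisted points only at nodes.

Let $S\subset\Sigma$ be the preimage of $D$. The function $F$ has positive winding number along the boundary of a small neighbourhood of any component of $S$. Hence $u_i$ meets $D$ in the corresponding part of its domain for large $i$. As $u_i$ meets $D$ only once, $S$ is connected and is mapped to $\lim\kappa(u_i)$.

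Every non-constant component meets $S$, and it does so only once because $\Sigma$ is a tree of spheres. A node outside $S$ would cut off a subtree disjoint from $S$. That subtree would be constant, contradicting stability.

If $\lim\kappa(u_i)\neq q_\infty$, each non-constant component contributes at least $1$ to $D\cdot\ell=1$. So there is only one, and by stability it is the whole limit. It lies in $\M$.
\end{proof}

We call the limits with $\kappa(u_i)\to q_\infty$ \emph{degenerate curves}, and we let $Z$ be the union of their images. By the maximum principle, $Z\cap O=\emptyset$. A non-constant component $w$ of a degenerate curve factors as $w=v\circ\varphi$, where $v$ is a simple orbifold sphere and $\varphi$ has degree $d\geq1$. Exactly one point of the domain of $v$ lies over $D$, and
\begin{equation}\label{dk}
D\cdot v=k/p,\qquad k\geq1,\qquad dk\leq p.
\end{equation}
The curve $v$ may also have twisted points over $o$.

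\subsection{The monodromy homomorphism}
Let $\gamma$ be a closed oriented curve in $\widehat W\setminus Z$ which is transverse to $\ev$. By Lemma \ref{limit}, the fibre product $\gamma\times_{\widehat W}\U$ is a closed oriented 1-manifold. We map it to $D\setminus\{q_\infty\}$ by $\kappa$. Let $\psi(\gamma)\in G_+$ be the image of the resulting class under the homomorphism
$$H_1(D\setminus\{q_\infty\})\to G_+$$
that classifies the covering by $\C^{n-1}\setminus\{0\}$. The map $\psi$ is additive and has the following properties.
\begin{enumerate}[label=\textrm{(m\arabic*)}]
\item\label{m1} If $\gamma$ bounds a compact oriented surface in $\widehat W\setminus Z$ transverse to $\ev$, then $\psi(\gamma)=0$. Indeed, the fibre product with this surface is compact by Lemma \ref{limit}.
\item\label{m2} If $\gamma\subset O$, then $\psi(\gamma)$ is the class of $\gamma$ in $\pi_1(X\setminus X_0)=G_+$. Every element of $G_+$ occurs in this way.
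\end{enumerate}
Consequently, hypothesis \ref{i} holds as soon as $\psi$ induces a homomorphism on $H_1(\widehat W)$.

\section{Computations: the locus swept by degenerate curves}\label{comp}
\subsection{Dimension three}
\begin{prop}\label{dim3}
Hypothesis \ref{ii} implies hypothesis \ref{i}.
\end{prop}
\begin{proof}
We may assume $p\geq2$, so that $|G_-|\geq2$. We use that distinct simple curves in an almost complex 4-orbifold intersect positively \cite{Chen}. Since $\ell\cdot\ell=0$, distinct curves in $\M$ are disjoint.

Let $v$ be a simple curve underlying a component of some degenerate curve. It misses the standard lines in $O$, so $v\cdot\ell=0$. Any degenerate curve $C$ has class $\ell$ and meets $v$ at $q_\infty$. Therefore $v$ underlies a component of $C$. This shows that $Z$, if not empty, is the image of any single degenerate curve. In particular $\widehat W\setminus Z$ is open and connected. Over this set $\ev$ is proper of degree one, hence surjective.

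We can therefore choose pairwise distinct $u_i\in\M$ passing through points that tend to $o$. A subsequence converges to a curve with a non-constant component $w$ through $o$. By Lemma \ref{limit} there is no node over $o$. So on a small disc there are lifts $\tilde u_i\to\tilde w$ to the chart $\C^2$ at $o$, with $\tilde w(0)=0$.

Let $h\in G_-$. If the image germs of $\tilde w$ and $h\tilde w$ were different, they would have an isolated positive intersection at the origin. Then $\tilde u_i$ would meet $h\tilde u_j$ for large $i\neq j$, which is impossible. So the image germ of $\tilde w$ is invariant under $G_-$. The action is free away from the origin, so $w$ has covering multiplicity $d\geq|G_-|$. In particular $w\notin\M$, and \eqref{dk} gives
$$p\leq|G_-|\leq d\leq p.$$
Hence $d=p$ and $k=1$. It follows that $w=v\circ\varphi$ is the only non-constant component of the limit, and that $Z$ is the image of $v$.

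By \ref{m1}, $\psi$ is a homomorphism on $H_1(\widehat W\setminus Z)$. This group maps onto $H_1(\widehat W)$, and the kernel is generated by the boundary of a small disc $\delta$ transverse to $v$ at a generic point. We take $\delta$ transverse to $\ev$ and disjoint from $O$. Then
$$\kappa:\delta\times_{\widehat W}\U\to D\setminus\{q_\infty\}\cong\C^*$$
is a proper map of a surface with compact boundary. Its degree is $0$ near infinity. Near $q_\infty$ its degree is, up to sign, the intersection number of $\delta$ with $u_i$ for large $i$, which is $d=p$. So the boundary of this surface winds $\pm p$ times around $q_\infty$, and $\psi(\partial\delta)=0$. Thus $\psi$ descends to $H_1(\widehat W)$.
\end{proof}

\subsection{Higher dimensions}
\begin{prop}\label{high}
Let $n\geq3$. Suppose that $G_+$ is cyclic, that both $G_\pm$ are terminal, and that $c_1(X)=0$ in $H^2(X;\Q)$. Then hypothesis \ref{i} holds.
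\end{prop}
\begin{proof}
Again we may assume $p\geq2$. As $c_1(X)=0$, the class $c_1(\overline X)$ is a multiple of the dual of $D$. Evaluation on $\ell$ gives $c_1(v)=2D\cdot v$ for every closed curve $v$. By \cite{CR}, the space of orbifold spheres $v$ with $s$ twisted points has complex expected dimension $c_1(v)+n-3+s$ minus the sum of the ages of the monodromies.

Let $v$ be as in \eqref{dk}, and let $h_1,\dots,h_a\in G_-$ be its monodromies over $o$. Suppose first that $k<p$. The monodromy at $q_\infty$ is then $g^{-k}$. On the coordinates $(1/z_1,z')$ it acts with age
$$\frac kp+\sum_{j\geq2}\bigl(1-\theta_j(g^k)\bigr)=\frac{2k}p+n-1-\age(g^k).$$
So $v$ lies in a moduli space of complex dimension
$$\age(g^k)-1+\sum_{i=1}^a\bigl(1-\age(h_i)\bigr)\ \leq\ \age(g^k)-1\ =\ n-1-\age(g^{-k})\ <\ n-2.$$
Here we used that $G_-$ and $G_+$ are terminal. The dimension is an integer, so it is at most $n-3$.

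If $k=p$, then $d=1$ and $v$ has no twisted points. Spheres with $c_1=2$ through the point $q_\infty$ form a space of dimension $0\leq n-3$.

All these moduli spaces are regular. Hence $Z\cap\widehat W$ is covered by countably many smooth images of manifolds of real dimension at most $2n-4$. Generic curves and surfaces in $\widehat W$ therefore miss $Z$ and are transverse to $\ev$. By \ref{m1}, $\psi$ induces a homomorphism on $H_1(\widehat W)$.
\end{proof}

\section{The application to cobordisms}\label{app}
The remaining input consists of two propositions, whose proofs are postponed to Section \ref{floer}.

\begin{prop}\label{term}
Under hypothesis \ref{iii}, $c_1(X)=0$ in $H^2(X;\Q)$ and $G_-$ is terminal.
\end{prop}

\begin{prop}\label{ages}
Suppose that $G_\pm$ are cyclic and that both inclusions $Y_\pm\to W$ induce isomorphisms on $\pi_1$. Use them to identify $G_-$ with $G_+$. Then $\age_+(h)\leq\age_-(h)$ for every $h\neq1$, where $\age_\pm$ denotes the age in $G_\pm$.
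\end{prop}

\subsection{The proof of Theorem \ref{main}}
By Propositions \ref{dim3}, \ref{high} and \ref{term}, we may assume \ref{i}. Put $G=G_+$. The covering of $W$ extends to an orbifold covering $\widetilde X_0\to X_0$, and $\widetilde X_0$ is an exact orbifold filling of the standard sphere. For $n\geq2$ every such filling is a manifold \cite[Theorem C]{GZ}. It is therefore diffeomorphic to a ball by the Eliashberg--Floer--McDuff theorem \cite{McD}.

So $G$ acts on a ball, freely away from the preimages of $o$, and the stabilizer of each preimage is isomorphic to $G_-$. A fixed point of an element $h\neq1$ has index $+1$, since the linearization of $h$ is unitary without eigenvalue $1$. The Lefschetz number is $1$, so $h$ has exactly one fixed point. Counting pairs consisting of such an element and its fixed point gives
$$|G|-1=\frac{|G|}{|G_-|}\bigl(|G_-|-1\bigr).$$
Thus $|G_-|=|G|$, and $o$ has a single preimage $\tilde o$. The covering space of $W$ is a ball minus a small open ball, so $W$ is an h-cobordism.

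Let $V_+=\C^n$ and $V_-=T_{\tilde o}\widetilde X_0$, viewed as unitary representations of $G$. Their images in $U(n)$ are $G_+$ and a conjugate of $G_-$. It remains to prove that $V_+\cong V_-$.

We glue $\widetilde X_0$ to the unit ball of $V_+$ along the boundary. This gives a smooth action on a homology sphere with two fixed points, which is free elsewhere. For such an action the two tangent representations are isomorphic over $\R$ \cite[Theorem 7.27]{AB}. Hence $V_+\cong V_-$ as real representations.

Fix $h\in G$ of order $r$. If $r\leq2$, then $h$ acts by the same scalar on $V_+$ and $V_-$. Let $r\geq3$. For $a\in(\Z/r)^\times$, let $\mu(a)$ be the multiplicity of the eigenvalue $e^{2\pi ia/r}$ of $h$ on $V_+$ minus its multiplicity on $V_-$. The real isomorphism says that $\mu(-a)=-\mu(a)$.

We apply Proposition \ref{ages} to the covering of $W$ with fundamental group $\langle h\rangle$. By \eqref{agesum}, all of its inequalities are equalities. With $\{\cdot\}$ the fractional part, this reads
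$$\sum_a\mu(a)\{ka/r\}=0\qquad\text{for all }k\in\Z/r.$$
Let $t\in(\Z/r)^\times$. We multiply by $e^{2\pi ikt/r}$, sum over $k$, and use
$$\sum_k\{ka/r\}e^{2\pi ikt/r}=-\tfrac12-\tfrac i2\cot(\pi ta^{-1}/r),$$
where $a^{-1}$ is the inverse modulo $r$. This yields $\sum_a\mu(a)\cot(\pi ta^{-1}/r)=0$. Now we multiply by $\chi(t)$, where $\chi$ is an odd Dirichlet character modulo $r$, and sum over $t$:
$$0=\Bigl(\sum_a\mu(a)\chi(a)\Bigr)\sum_b\chi(b)\cot\frac{\pi b}r=\Bigl(\sum_a\mu(a)\chi(a)\Bigr)\frac{2r}\pi L(1,\chi).$$
By Dirichlet's theorem $L(1,\chi)\neq0$. So the odd function $\mu$ is orthogonal to all odd characters, and $\mu=0$. The representations $V_\pm$ thus have the same character, and they are unitarily equivalent. This proves the theorem.\qed

\subsection{Index control via Floer theory}\label{floer}
From now on $G_\pm$ are cyclic, and all homology groups have rational coefficients.

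\subsubsection{Orbits and planes}
We take $G_+$ diagonal. We give $Y_+$ the contact form $\alpha$ of an irrational ellipsoid, with Reeb flow $z_j\mapsto e^{2\pi iw_jt}z_j$, and we write the end of $X$ as a cone with $\lambda=r\alpha$. Over the end, the line bundle $K=\det_\C TX$ has a flat connection coming from $\C^n$. This connection defines rational Conley--Zehnder indices, and we put $\deg\gamma=\mu_{CZ}(\gamma)+n-3$.

A closed Reeb orbit has class $g$ if it lifts to a path from $z$ to $gz$. The periods in this class are the numbers $(\theta_j(g)+b)/w_j$ with $1\leq j\leq n$ and $b\in\Z_{\geq0}$. Consider an orbit $\gamma$ of class $g$. Let $l_j$ be the number of smaller periods coming from the $j$-th axis, and put $l=\sum l_j$. The $j$-th coordinate contributes $2\theta_j(g)+2l_j-1$ to $\mu_{CZ}(\gamma)$, except that the $-1$ is absent for the axis containing $\gamma$. Hence
\begin{equation}\label{deg}
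\deg\gamma=2\age(g)-2+2l,
\end{equation}
and there is exactly one orbit for each $g\in G_+$ and $l\geq0$. All orbits are good.

We use the model of positive symplectic homology in \cite{ZI,GZ}. The Hamiltonian vanishes on $X\setminus\{r>3\}$. It is a small perturbation of a convex function of $r$ on $\{r>3\}$, and it is linear of large slope at infinity. The almost complex structure is domain independent where the Hamiltonian vanishes, and generic in $\{r>3\}$. Each Reeb orbit $\gamma$ with period below the slope gives two generators of positive action, which we grade by
$$|\check\gamma|=\deg\gamma-2n+2,\qquad|\hat\gamma|=|\check\gamma|+1.$$
Trajectories go from $s=+\infty$ to $s=-\infty$ and decrease the action. By exactness there is no bubbling.

A \emph{plane} is a Floer solution asymptotic to a generator at $+\infty$, which converges at $-\infty$ to an interior point of the region where the Hamiltonian vanishes. We call this point its \emph{centre}. Counting rigid planes, modulo translation, with centre at a given smooth point defines a cocycle $P$. Its values on cycles do not depend on the point. It computes the coefficient of the unit under the connecting map from positive symplectic homology to $H^*(X)$.

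For the model $X=\C^n/G_+$, rational symplectic cohomology vanishes \cite[Theorem B]{GZ}. By the exact triangle of \cite[Theorem A]{GZ}, positive symplectic homology then has dimension $|G_+|$, and $P$ is non-zero on it. In each class $g$, the generator $\check\gamma$ with $l=0$ has the lowest degree and represents a non-zero homology class. So we have the following fact.
\begin{itemize}
\item[$(*)$] For $\C^n/G_+$, the generators $\check\gamma$ with $l=0$ form a basis of positive symplectic homology, and $P$ is non-zero on the contractible one, which has degree $0$.
\end{itemize}

\subsubsection{The filtration}
In this subsection and the next we assume \ref{iii}. Then $\deg\gamma>0$ for all $\gamma$ by \eqref{deg}. Since $n\geq3$, families of Floer solutions of dimension at most two modulo translation generically avoid $o$.

We pass to the $S^1$-equivariant theory, defined by the Borel construction over $S^{2N+1}$ \cite{BO,ZII}. Its generators are pairs $(x,j)$ with $0\leq j\leq N$, graded by $|x|+2j$. We abbreviate such a pair to $x$. Trajectories and planes are pairs $(u,\zeta)$, taken modulo $S^1$, where $\zeta$ is a gradient line in $S^{2N+1}$ and $u$ solves the Floer equation for the data along $\zeta$. For planes, no condition is imposed on $\zeta(-\infty)$. The generators with $j=0$ span the ordinary complex.

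As $c_1(X)$ is not yet known to vanish, we keep track of trivializations. A \emph{lift} of a loop $y$ is a homotopy class of trivializations of $y^*K$. If $y$ lies in the end and has class $g$, then a lift is determined by its winding number $m\in\age(g)+\Z$ relative to the flat connection. We call $m$ the \emph{level}. Let $C_k$ be spanned by the lifted generators $(x,m)$ with
$$|x|-2m=k\in\Z.$$
A trajectory transports lifts, and its index is the difference of the two integer degrees. A plane determines a lift of its asymptote, namely the one that extends over the plane. So $C_*$ is a chain complex, and $P$ is a cocycle on $C_0$. Trajectories contained in the end preserve the level.

Only generators with $m\leq0$ and $k\leq2$ will matter, and there are finitely many of them. We take the slope and $N$ so large that the truncations do not affect these degrees.

We now stretch the neck. That is, we shrink the interior of $X$ so that the cone extends to $\{r\geq\varepsilon\}$, and we let $\varepsilon\to0$ along a sequence. On the cone we use fixed generic data, cylindrical for $r\leq3$. We place the point defining $P$ in $\{r=2\}$.

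\begin{lem}\label{neck}
There is $\rho>0$ such that the following holds for small $\varepsilon$.
\begin{enumerate}[label=\textrm{(\arabic*)}]
\item A trajectory of index $1$ or $2$ either strictly lowers the level or is contained in $\{r\geq\rho\}$.
\item A plane counted by $P$ either has an asymptote of level $m>0$ or is contained in $\{r\geq\rho\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider trajectories from $(x,m)$ to $(y,m')$ of index $\iota\in\{1,2\}$ which reach smaller and smaller values of $r$ as $\varepsilon\to0$. A subsequence converges to a building. As in \cite[Section 9.5]{CO} and \cite{ZI}, its top level is a possibly broken trajectory from $x$ to $y$ in the symplectization, with negative punctures at Reeb orbits $\gamma_1,\dots,\gamma_a$, $a\geq1$. The chain from $x$ to $y$ is not interrupted at the negative end or at a constant loop, because such loops have action zero in the limit, whereas $y$ has positive action.

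The top level has index
$$I=|x|-|y|-\sum_i\deg\gamma_i=\iota+2(m-m')-\sum_i\deg\gamma_i.$$
Its pieces are regular, and translation acts freely on a punctured piece, so $I\geq1$. The class of $x$ in $G_+$ is the product of the classes of $y$ and of the $\gamma_i$. Age is additive modulo $\Z$, so \eqref{deg} gives $I\equiv\iota\bmod2$. Therefore $I\geq\iota$, and
$$2(m-m')\geq\sum_i\deg\gamma_i>0.$$

For planes, the same action argument shows that the top level connects $x$ to the centre. It has at least one negative puncture. Its dimension modulo translation is $|x|-\sum\deg\gamma_i=2m-\sum\deg\gamma_i$, and this must be non-negative. So $m>0$.
\end{proof}

Let $F_{\leq m}$ and $F_{<m}$ be the subcomplexes defined by the level, and let $C(m)=F_{\leq m}/F_{<m}$. Lemma \ref{neck} also applies to $\C^n/G_+$, where all trajectories preserve the level and all planes have level $0$. Thus $C(m)$, and the cocycle induced by $P$ on $C(0)$, are the same as for $\C^n/G_+$.

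\begin{lem}\label{graded}
For $m\leq0$ the following holds.
\begin{enumerate}[label=\textrm{(\arabic*)}]
\item $H_k(C(m))=0$ for odd $k\leq1$.
\item The map $S:H_0(C(m))\to H_{-2}(C(m))$, given by the cap product with the hyperplane class of $\C P^N$, is surjective.
\item $P$ vanishes on $F_{<0}$ and is non-zero on $H_0(C(0))$.
\end{enumerate}
\end{lem}
\begin{proof}
In the spectral sequence of the action filtration, a good orbit $\gamma$ contributes one copy of $\Q$, in the degree $|\check\gamma|-2m$ \cite{BO}. This degree is even by \eqref{deg}, which proves (1). In the Gysin sequence \cite{BO}, the cokernel of $S$ embeds in the non-equivariant homology in degree $-1$. This group vanishes by $(*)$, which proves (2). Statement (3) follows from Lemma \ref{neck} and $(*)$.
\end{proof}

\subsubsection{The first Chern class}
Extend the flat connection to a unitary connection $\nabla$ on $K$ over $\widehat W$. Put $\nu=|G_+|$ and $E=K^{\otimes\nu}$, so that $E$ has a parallel trivialization $\Omega$ over the end.

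Let $y$ be a loop in $\widehat W$ with a lift $\tau$. Consider the sections $f$ of $y^*E$ which solve $\nabla_tf=i\beta f$ for some real constant $\beta$ and lie in the homotopy class $\tau^{\otimes\nu}$. Together with zero they form a complex line $\Lambda_{y,\tau}$. Rotation of loops preserves this construction. So we obtain a line bundle $\Lambda$ over
$$\mathcal B=\bigl(\{\text{lifted loops}\}\times S^{2N+1}\bigr)/S^1.$$
We need it on two subsets.
\begin{itemize}
\item Over loops in $\{r\geq\rho\}$ of level $m$, the line is spanned by $e^{2\pi i\nu mt}\Omega$. So there $\Lambda$ is the pull-back of $\mathcal O(\pm\nu m)$ from $\C P^N$.
\item Over constant loops with their constant trivializations, $\Lambda$ is the pull-back of $E$.
\end{itemize}
Choose a generic section $\sigma$ of $\Lambda$ with the following restrictions. On the first subset it is pulled back from $\C P^N$, and it equals $\Omega$ when $m=0$. On the second it is pulled back from a generic section $e$ of $E$ which equals $\Omega$ on $\{r\geq\rho\}$.

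The cap product with $c_1(\Lambda)$ is the chain map
$$\Gamma:C_k\to C_{k-2}$$
which counts parametrized trajectories $(u,\zeta)$ of index $2$ with $\sigma([u(0,\cdot),\zeta(0)])=0$. By Lemma \ref{neck} and the choice of $\sigma$,
\begin{equation}\label{grGamma}
\Gamma\text{ preserves the filtration and induces }\pm\nu m\,S\text{ on }H_*(C(m)).
\end{equation}

Let $a:\Sigma\to W$ be a generic map of a closed oriented surface. Counting planes modulo translation whose centre lies on $a$ defines a cocycle $A:C_{-2}\to\Q$.

\begin{lem}\label{cap}
For every cycle $\xi\in C_0$ we have $A(\Gamma\xi)=\pm\nu\langle c_1(X),a\rangle P(\xi)$.
\end{lem}
\begin{proof}
The planes with asymptote in $C_0$ and centre on $a$ form a space of dimension $2$ modulo translation. The parametrized ones satisfying $\sigma([u(0,\cdot),\zeta(0)])=0$ therefore form a 1-manifold. It has three kinds of ends.

If the plane breaks and the circle $\{s=0\}$ stays on the upper piece, that piece is counted by $\Gamma$ and the lower one by $A$. These ends contribute $A(\Gamma\xi)$.

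If the plane breaks and the circle stays on the lower piece, the upper piece is counted by the differential. These ends cancel because $\xi$ is a cycle.

Otherwise the circle shrinks to the centre, and $\sigma$ converges to the value of $e$ at the centre. These ends correspond to the planes whose centre is a zero of $a^*e$. The signed number of such zeros is $\nu\langle c_1(X),a\rangle$, and each of them contributes $P(\xi)$.
\end{proof}

\begin{lem}\label{c1}
Under hypothesis \ref{iii}, $c_1(X)=0$ in $H^2(X;\Q)$. Moreover, the ordinary Floer complex has a cycle of degree $0$ on which $P$ is non-zero.
\end{lem}
\begin{proof}
By Lemma \ref{graded}(1), the groups $H_0$ and $H_{-2}$ of $F_{\leq0}$ and of $F_{<0}$ are finitely filtered, and the graded pieces are the corresponding groups of the complexes $C(m)$. By \eqref{grGamma} and Lemma \ref{graded}(2), $\Gamma$ is surjective on each graded piece with $m<0$. Hence
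$$\Gamma:H_0(F_{<0})\to H_{-2}(F_{<0})$$
is surjective.

By Lemma \ref{graded}(3) there is $\xi\in H_0(F_{\leq0})$ with $P(\xi)\neq0$. The map $\Gamma$ induces zero at level $0$, so $\Gamma\xi\in H_{-2}(F_{<0})$. Thus $\Gamma\xi=\Gamma\eta$ for some $\eta\in H_0(F_{<0})$. Now
$$\Gamma(\xi-\eta)=0,\qquad P(\xi-\eta)=P(\xi)\neq0.$$
Lemma \ref{cap} gives $\langle c_1(X),a\rangle=0$ for every $a$. Since $H_2(W)=H_2(X)$, the first claim follows.

As $H^1(Y_+;\R)=0$, the curvature of $\nabla$ now has a primitive which vanishes on the positive end. So every trajectory preserves the level. By Lemma \ref{neck}, the ordinary complex in degrees at most $1$ agrees with that of $\C^n/G_+$, and the second claim follows from $(*)$.
\end{proof}

\subsubsection{Proofs of Proposition \ref{term} and Proposition \ref{ages}}
We return to the ordinary complex and to any $n\geq2$. When $c_1(X)=0$, this complex is $\Q$-graded by $|x|$. The next lemma is the simplest instance of the product structure on orbifold symplectic cohomology discussed in \cite{GZ}. In this instance transversality holds.

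\begin{lem}\label{twisted}
Suppose that $c_1(X)=0$ in $H^2(X;\Q)$, and that there is a cycle $\xi$ of degree $0$ with $P(\xi)\neq0$. Then for every $h\in G_-\setminus\{1\}$ there is $g\in G_+$ such that $\age(g)\leq\age(h)$, and such that $g$ and $h$ are freely homotopic in $W$.
\end{lem}
\begin{proof}
The parametrized planes with asymptote $x$ and unconstrained centre form a space of dimension $|x|+2n+1$. Requiring the centre, or a fixed point of the cylinder, to be a twisted point over $o$ with monodromy $h'$ lowers the dimension by $2\age(h')$. All these solutions pass through $\{r>3\}$, so they are regular for generic data.

Consider the solutions asymptotic to the generators in $\xi$ which have a twisted centre with monodromy $h$ and a twisted point at $(0,0)$ with monodromy $h^{-1}$. By \eqref{agesum} they form a 1-manifold. Its ends are of three kinds.
\begin{enumerate}[label=\textrm{(e\arabic*)}]
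\item\label{e1} The solution breaks at a generator above both twisted points. These ends cancel because $\xi$ is a cycle.
\item\label{e2} It breaks at a generator $y$ between the two twisted points.
\item\label{e3} It breaks at a constant loop above both twisted points.
\end{enumerate}
In case \ref{e3} the lower piece has no energy. It is the constant sphere at $o$ with monodromies $h$ and $h^{-1}$, and its node is untwisted because $G_-$ is abelian. The obstruction space of this sphere has dimension $\age(h)+\age(h^{-1})-n=0$, so it is regular. The upper piece is a rigid plane with untwisted centre $o$.

Conversely, gluing at the node produces exactly one end from each such plane. Indeed, the argument of the gluing parameter is fixed by the position of the twisted point, and the $|G_-|$ ways of identifying the node are permuted transitively by the automorphisms of the constant sphere. Since the constant sphere carries the complex orientation, the signs of these ends agree with those of the planes up to a global sign.

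When the point constraint moves from $o$ to a nearby smooth point, each plane centred at $o$ gives $|G_-|$ planes of the same sign, one for each preimage of the point in the chart. So the ends \ref{e3} contribute $\pm P(\xi)/|G_-|\neq0$.

It follows that an end \ref{e2} exists. Its lower piece is a rigid plane with asymptote $y$ and twisted centre $h$, so $|y|+2n=2\age(h)$. If $g$ is the class of $y$, then \eqref{deg} gives $|y|+2n\geq2\age(g)$. The plane also shows that $g$ and $h$ are conjugate in the orbifold fundamental group of $X$, which is $\pi_1(W)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{term}]
Lemma \ref{c1} gives $c_1(X)=0$ and verifies the assumptions of Lemma \ref{twisted}. So every $h\in G_-\setminus\{1\}$ satisfies $\age(h)\geq\age(g)>1$ for some $g\in G_+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ages}]
The universal orbifold covering $\widetilde X$ of $X$ is the completion of a smooth exact filling of the standard sphere. It is contractible \cite{McD}, so $c_1(X)=0$ in $H^2(X;\Q)$. The symplectic cohomology of such a filling vanishes \cite[Corollary 6.5]{SeiB}, \cite[Corollary B]{ZI}. So for large slope and the lifted Floer data, there is a cycle $\tilde\xi$ of degree $0$ in $\widetilde X$ with $P(\tilde\xi)=1$.

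Trajectories and planes with contractible asymptotes lift to $\widetilde X$. Hence the projection $\xi$ of $\tilde\xi$ is a cycle. Summing over the preimages of the point constraint gives $P(\xi)=|G_+|$. Lemma \ref{twisted} now applies, and the element $g$ it provides equals $h$ because $\pi_1(W)=G_\pm$ is abelian.
\end{proof}

\end{document}
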